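\documentclass[10pt,a4paper]{article}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\Ric}{\mathsf{Ric}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Two-Point Volume Comparison and Rectifiability\\ for Limits of Finsler Manifolds}
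\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study measured Gromov-Hausdorff limits of $n$-dimensional Finsler manifolds which satisfy the curvature-dimension condition $\CD(K,N)$ for some finite $N\geq n$. The Finsler norms are allowed to degenerate arbitrarily along the sequence. We prove that the $n$-dimensional density of the limit measure exists and is positive almost everywhere. The set where it is finite is {\em $n$-rectifiable}, and almost every point of it has a unique tangent cone, which is a normed space. In particular, {\em every non-collapsed limit is rectifiable}.

The main tool is a subadditivity inequality for the joint volume distortion of two points on a geodesic. Its exponent is $n$ rather than $N$. As a further application, a closed Finsler manifold of almost non-negative $N$-Ricci curvature has first Betti number at most $n$.
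\end{abstract}

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Sturm \cite{sa,sb} and Lott \& Villani \cite{lv} expresses a lower Ricci bound $K$ and an upper dimension bound $N$ through optimal transportation. It passes to measured Gromov-Hausdorff limits. By a theorem of Ohta \cite{oh}, a Finsler manifold with a smooth measure satisfies it if and only if $\Ric_N\geq K$. Limits of Finsler manifolds are therefore the basic examples of $\CD(K,N)$ spaces which are neither smooth nor Riemannian. They include all finite-dimensional normed spaces, so their geodesics may branch.

Bacher \& Sturm \cite{bs} investigated the passage from small sets to the whole space, to products and to coverings. For essentially non-branching spaces of finite measure, the local-to-global problem was settled by Cavalletti \& Milman \cite{cm}. Rajala \cite{rb} showed that the answer is negative in general. The opposite direction, from the curvature condition to the structure at small scales, is much less understood. The central questions are
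\begin{itemize}
\item[$\vartriangleright$] whether a $\CD(K,N)$ space is {\em rectifiable}, i.e.\ covered up to a null set by countably many Lipschitz images of subsets of Euclidean spaces, with absolutely continuous measure;
\item[$\vartriangleright$] whether its {\em tangent cone} is unique and a normed space at almost every point.
\end{itemize}
Positive answers are available in the following situations.
\begin{itemize}
\item For limits of Riemannian manifolds \cite{cc} and for spaces with the Riemannian curvature-dimension condition \cite{mn,brs}. These results rely on the splitting theorem and on the Hilbert structure of the Sobolev space.
\item For spaces which are assumed to have unique tangents and, for some exponent, positive lower and finite upper density almost everywhere. This is due to Magnabosco, Mondino \& Rossi \cite{mmr} and Magnabosco \& Rossi \cite{mr}.
\item For spaces with the measure contraction property which are non-collapsed relative to the parameter $N$. This is recent work of Li, reported in \cite{mr}.
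\end{itemize}

On a Finsler $n$-manifold the last situation corresponds to $N=n$, and this forces the S-curvature of the measure to vanish identically. In contrast, every closed Finsler manifold satisfies $\Ric_N\geq K$ for any $N>n$ and a suitable $K$. For $N>n$ the Bishop-Gromov inequality has the wrong exponent and does not control $n$-dimensional densities. Moreover, a Ricci bound does not control the convexity of the norms, so that uniform elliptic estimates are unavailable.

\bigskip

This paper answers both questions for the top-dimensional part of every limit of Finsler manifolds. Let $(\X,\dd,\m)$ be a limit of complete reversible Finsler $n$-manifolds $(\M_i,F_i,\m_i)$ with $\Ric_N\geq K$, where $N<\infty$. We prove (Theorem \ref{main} and Corollary \ref{noncoll}):
\begin{itemize}
\item[$\rightarrow$] The density $\theta(x)=\lim_{r\to0}\m(B_r(x))/(\omega_nr^n)$ exists in $(0,\infty]$ for $\m$-almost every $x$.
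\item[$\rightarrow$] The set $\{\theta<\infty\}$ is $n$-rectifiable. At almost every point of it the tangent cone is unique and is an $n$-dimensional normed space.
\item[$\rightarrow$] If the sequence does not collapse, then this set has full measure. This holds, for instance, if $\m_i$ is the Hausdorff measure $\Ha^n$, normalized on a unit ball, and the volume of that ball stays bounded away from zero.
\end{itemize}
Nothing is assumed about the norms, about branching, or about the tangent cones of $\X$.

The two questions above are {\em not} settled here in general. Our method says nothing about rectifiability of the collapsed part $\{\theta=\infty\}$, nor about $\CD(K,N)$ spaces without a smooth approximation.

\bigskip

The usual comparison theorems fix one end of a geodesic and move the other. We move both. Consider the map $(\gamma_0,\gamma_1)\mapsto(\gamma_s,\gamma_t)$, defined through minimal geodesics, and write its Jacobian with respect to $\m\otimes\m$ as
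$$(t-s)^n\,e^{\D(s,t)-\D(0,1)}.$$
We show that $(t-s)\,\D(s,t)$ is {\em subadditive} if $\Ric_\infty\geq0$, and that $\D(s,t)$ hardly depends on $t$ for short interior intervals. The uncontrolled weights coming from the Finsler structure cancel in these statements. It follows that, at finite density, most short geodesics of $\X$ extend to a definite length. Distance functions from far away points then separate nearby points, and this produces $n$ independent coordinates.

As a by-product we obtain an integrated Bishop-Gromov inequality with exponent $n$ on coverings of closed manifolds (Theorem \ref{bishop}). It implies $b_1(\M)\leq n$ under almost non-negative $N$-Ricci curvature (Corollary \ref{betti}), where the classical volume argument gives $b_1(\M)\leq N$.

\medskip

Several ingredients have predecessors. The Jacobi field in the proof of subadditivity is an infinitesimal form of Juillet's geodesic inversion in the Heisenberg group \cite{ju}. Under infinite subdivision the inequality turns into a familiar weighted comparison estimate, cf.\ Wei \& Wylie \cite{ww}. The interior estimate is a version, along a single geodesic, of the $L^2$ Hessian bound of Colding \& Naber \cite{cn}. The use of differentiability to turn separation of points into a bound on the dimension goes back to Cheeger \cite{ch}.

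\section{Two-Point Distortion Coefficients}

In this section $(\M,F,\m)$ is a connected smooth manifold of dimension $n\geq2$ without boundary. It carries a complete reversible Finsler metric $F$, smooth and strongly convex off the zero section, and a measure $\m$ with smooth positive density. We write $\dd$ for the distance and $\m^2:=\m\otimes\m$. For the standard facts of Finsler geometry used below see \cite{ohb}.

{\em Geodesics} are minimizing, have constant speed, and are parametrized on $[0,1]$. We put $e_t(\gamma):=\gamma_t$. A geodesic is called {\em regular} if $\gamma_1$ is different from $\gamma_0$ and is not a cut point of $\gamma_0$. For $\m^2$-almost every pair of points there is a unique geodesic joining them, and it is regular. A regular geodesic contains no pair of conjugate points, and each of its subsegments is the only geodesic between its end points. We identify regular geodesics with their pairs of end points.

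Fix a regular geodesic $\gamma$ of length $\ell$. Let $g=g_{\dot\gamma}$ be the fundamental tensor along $\gamma$, and define $\psi:[0,1]\to\R$ by
$$\m=e^{-\psi(t)}\,\mathrm{vol}_g\quad\text{on }T_{\gamma_t}\M.$$
In a parallel $g$-orthonormal frame, the Jacobi equation reads $Y''+RY=0$, where $R(t)$ is symmetric and $\tr R=\Ric(\dot\gamma)$. For $N\in(n,\infty)$ one sets
$$\Ric_\infty(\dot\gamma):=\Ric(\dot\gamma)+\psi'',\qquad \Ric_N(\dot\gamma):=\Ric_\infty(\dot\gamma)-\frac{(\psi')^2}{N-n}.$$
The condition $\Ric_N\geq K$ means $\Ric_N(v)\geq KF(v)^2$ for all $v$. It becomes weaker as $N$ grows, so the case $N=n$ is included in what follows.

Let $J_s$ be the matrix solution of the Jacobi equation with $J_s(s)=0$ and $J_s'(s)=I$. Then $\det J_s(t)>0$ for $t>s$. Constancy of the Wronskian gives $J_t(s)=-J_s(t)^T$.

\begin{definition}
The two-point distortion coefficient of $\gamma$ is
$$\D(s,t)=\D_\gamma(s,t):=\log\frac{\det J_s(t)}{(t-s)^n}-\psi(s)-\psi(t),\qquad 0\leq s<t\leq1.$$
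\end{definition}

\begin{lemma}[Change of variables]\label{change}
For $0\leq s<t\leq 1$, the map $T_{s,t}:(\gamma_0,\gamma_1)\mapsto(\gamma_s,\gamma_t)$ is smooth and injective on the set of regular geodesics. Its Jacobian with respect to $\m^2$ is
$$(t-s)^n\,e^{\D(s,t)-\D(0,1)}.$$
\end{lemma}

\begin{proof}
The pair $(\gamma_s,\gamma_t)$ determines the subsegment and hence $\gamma$. This gives injectivity.

The geodesic flow preserves the Liouville measure $\det(g_{ij}(x,v))\,dx\,dv$. Consider the map $(x,v)\mapsto(x,\exp_x((t-s)v))$ at $(x,v)=(\gamma_s,\dot\gamma_s)$. Its differential is block triangular, and in the orthonormal frames the $v$-derivative of the second component is $J_s(t)$. So the pull-back of $\m^2$ under $\dot\gamma_0\mapsto(\gamma_s,\gamma_t)$ has density $e^{-\psi(s)-\psi(t)}\det J_s(t)$ with respect to the Liouville measure. Now divide by the same expression for $(s,t)=(0,1)$.
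\end{proof}

We record the Riccati inequality in the two forms that will be needed.

\begin{lemma}\label{riccati}
Let $Y$ be a matrix solution of the Jacobi equation which is invertible on an interval $(a,b)\subseteq[0,1]$, and let $U:=Y'Y^{-1}$ be symmetric. Put $w:=\log|\det Y|-\psi$.
\begin{itemize}
\item[(i)] If $\Ric_\infty\geq K$, then $-w''\geq|U|^2+K\ell^2$, where $|U|$ is the Hilbert-Schmidt norm.
\item[(ii)] If $\Ric_N\geq K$ and $|K|\ell^2\leq1$, then for $u\in(a,b)$,
$$-\frac{2N}{b-u}\leq w'(u)\leq\frac{2N}{u-a}.$$
\end{itemize}
\end{lemma}

\begin{proof}
From $U'+U^2+R=0$ and $w'=\tr U-\psi'$ we get $-w''=|U|^2+\Ric_\infty(\dot\gamma)$. This proves (i). Since
$$|U|^2+\frac{(\psi')^2}{N-n}\geq\frac{(\tr U)^2}{n}+\frac{(\psi')^2}{N-n}\geq\frac{(w')^2}{N},$$
the assumptions of (ii) give $w''\leq1-(w')^2/N$. By comparison,
$$w'(u)\leq\sqrt N\coth\big((u-a)/\sqrt N\big)\leq 2N/(u-a).$$
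The lower bound follows by reversing time.
\end{proof}

The next inequality does not involve $N$. It is an equality in every Minkowski space.

\begin{theorem}[Subadditivity]\label{sub}
Assume that $\Ric_\infty\geq K$. Along every regular geodesic of length $\ell$, the function
$$\Phi(a,b):=(b-a)\,\D(a,b)+\tfrac16K\ell^2(b-a)^3$$
satisfies $\Phi(a,b)\leq\Phi(a,s)+\Phi(s,b)$ for all $0\leq a<s<b\leq1$.
\end{theorem}

\begin{proof}
Put $S:=J_s$, and let $C$ be the matrix solution with $C(s)=I$ and $C'(s)=0$. For $u\neq s$ define $B(u):=S(u)^{-1}C(u)$. The Wronskian identities $S^TS'=S'^TS$ and $S^TC'-S'^TC=-I$ give
$$B'=-(S^TS)^{-1}.$$
Also $B(u)=(u-s)^{-1}I+O(u-s)$ near $s$. Thus $B$ is symmetric and strictly decreasing on each side of $s$.

The solution $C-SB(a)$ vanishes at $a$ and equals $I$ at $s$. Hence $J_a=(C-SB(a))J_a(s)$, and
\begin{equation}\label{factor}
J_a(b)=J_s(b)\,H\,J_a(s)\qquad\text{with}\quad H:=B(b)-B(a).
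\end{equation}
The same formula shows that $B(u)-B(a)$ is invertible for all $u\in(s,b]$. It is positive definite for $u$ close to $s$. Therefore $H>0$.

Let $\lambda:=(b-s)/(b-a)$, so that $s=\lambda a+(1-\lambda)b$, and set
$$Y:=C-SQ,\qquad Q:=\lambda B(b)+(1-\lambda)B(a).$$
For $u\neq s$ we have $Y(u)=S(u)(B(u)-Q)$. By monotonicity, $B(u)-Q\geq(1-\lambda)H$ on $(s,b]$ and $B(u)-Q\leq-\lambda H$ on $[a,s)$. So $Y$ is invertible on $[a,b]$. Moreover $Y'Y^{-1}$ is symmetric, because $Y(s)=I$ and $Y'(s)=-Q$. The values at the ends are
$$Y(a)=\lambda J_a(s)^TH,\qquad Y(b)=(1-\lambda)J_s(b)H.$$
We eliminate $\det H$ by means of (\ref{factor}). For $w=\log|\det Y|-\psi$ this yields
\begin{align*}
w(s)&=-\psi(s),\\
w(a)&=\D(a,b)-\D(s,b)-\psi(s),\\
w(b)&=\D(a,b)-\D(a,s)-\psi(s).
\end{align*}
By Lemma \ref{riccati}(i),
$$w(s)\geq\lambda w(a)+(1-\lambda)w(b)+\tfrac12K\ell^2(s-a)(b-s),$$
that is,
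$$\D(a,b)+\tfrac12K\ell^2(s-a)(b-s)\leq(1-\lambda)\D(a,s)+\lambda\D(s,b).$$
It remains to multiply by $b-a$ and to use $3(s-a)(b-s)(b-a)=(b-a)^3-(s-a)^3-(b-s)^3$.
\end{proof}

We shall apply this to subdivisions into $k$ equal parts. For $l=0,\dots,k-1$ put
$$Z_l(\gamma):=\D\big(\tfrac lk,\tfrac{l+1}k\big)-\D(0,1).$$
Theorem \ref{sub} gives
\begin{equation}\label{mean}
\frac1k\sum_{l=0}^{k-1}Z_l\geq\frac{K\ell^2}{6}\Big(1-\frac1{k^2}\Big).
\end{equation}

From now on, $C$ and $c$ denote positive constants which depend only on $N$, unless stated otherwise.

\begin{proposition}[Interior estimate]\label{interior}
Assume that $\Ric_N\geq K$ with $N<\infty$, and that $|K|\ell^2\leq1$. Then
\begin{itemize}
\item[(i)] $\D(s,t)-\D(0,1)\geq(2N-n)\log(t-s)$ for $0\leq s<t\leq1$;
\item[(ii)] $|\D(s,t)-\D(s,t')|\leq C\sqrt{t'-s}$ for $\tfrac14\leq s<t\leq t'\leq\tfrac34$.
\end{itemize}
\end{proposition}

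\begin{proof}
\begin{itemize}
\item[(i)] Put $L(s,t):=\D(s,t)+n\log(t-s)$. Lemma \ref{riccati}(ii), applied to $J_s$ on $(s,1)$ and to $J_1$ on $(0,1)$, gives
$$L(s,t)\geq L(s,1)+2N\log\frac{t-s}{1-s},\qquad L(s,1)\geq L(0,1)+2N\log(1-s).$$
Add the two inequalities.

\item[(ii)] Let $Y$ be the solution from the previous proof for the triple $(0,\frac12,1)$. It is invertible on $[0,1]$. By Lemma \ref{riccati}(ii), $|w'|\leq8N$ on $[\frac14,\frac34]$. Part (i) of that lemma then gives $\int_{1/4}^{3/4}|U|^2\leq16N+1$. Hence
$$\beta:=\int_s^t|U|\leq C\sqrt{t-s}.$$
For $u\in[s,t]$, the singular values of $P(u):=Y(s)Y(u)^{-1}$ lie in $[e^{-\beta},e^{\beta}]$. Reduction of order in the Jacobi equation yields
$$J_s(t)=Y(t)\int_s^t(Y^TY)^{-1}du\;Y(s)^T=Y(t)Y(s)^{-1}\int_s^tP(u)P(u)^Tdu.$$
Taking determinants, we obtain
$$\big|\D(s,t)+2\psi(s)-w(t)+w(s)\big|\leq2n\beta.$$
So $|\D(s,t)+2\psi(s)|\leq C\sqrt{t-s}$. The same holds with $t'$ in place of $t$, and the claim follows.
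\end{itemize}
\end{proof}

\section{Stability under Convergence}

\begin{definition}
Let $K\in\R$ and $2\leq n<N<\infty$. A metric measure space $(\X,\dd,\m)$ is a Finsler limit of type $(n,K,N)$ if it is a pointed measured Gromov-Hausdorff limit of $n$-dimensional Finsler manifolds $(\M_i,F_i,\m_i,o_i)$ as in Section 2, with $\Ric_N\geq K$ and $\m_i(B_1(o_i))=1$.
\end{definition}

We fix such a limit and exclude the trivial case of a single point. All spaces are embedded isometrically into one proper metric space $\Z$, in such a way that $\M_i\to\X$ locally in the Hausdorff sense and $\m_i\to\m$ weakly. The space $\X$ is proper and geodesic, $\m$ has full support, and $\CD(K,N)$ holds \cite{oh,sb,lv,vi}. Put $r_0:=\frac1{10}(1+|K|)^{-1/2}$. By the Bishop-Gromov inequality, $\m$ is doubling on scales up to $10r_0$ with a constant depending only on $N$. In particular, the Lebesgue density theorem and the Vitali covering theorem hold. We write $\mathcal G(\X)$ for the space of geodesics.

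\medskip

Both results of this section rest on one construction. Let $O\subseteq\Z\times\Z$ be bounded and open, with $\m^2(O)>0$ and $\dd(x,y)<r$ for all $(x,y)\in O$. Then $\liminf_i\m_i^2(O)\geq\m^2(O)$. For large $i$, let $\pi_i$ be the probability measure on the regular geodesics of $\M_i$ under which $(\gamma_0,\gamma_1)$ has the law $\m_i^2|_O/\m_i^2(O)$. If $G$ is a Borel set of geodesics on which $\D(s,t)-\D(0,1)\geq-\alpha$, then Lemma \ref{change} gives
\begin{equation}\label{push}
(e_s,e_t)_*(\pi_i|_G)\leq\frac{e^{\alpha}}{(t-s)^n}\,\frac{\m_i^2}{\m_i^2(O)}.
\end{equation}
All these curves are $r$-Lipschitz and lie in a fixed compact subset of $\Z$. So any sequence of restrictions of the $\pi_i$ has a subsequence which converges weakly to a measure on $\mathcal G(\X)$. Testing with non-negative continuous functions shows that bounds of the form (\ref{push}) pass to the limit, with $\m^2/\m^2(O)$ on the right.

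\begin{proposition}[Contraction]\label{crude}
Let $O$ and $r$ be as above, with $|K|r^2\leq1$. There is a probability measure $\pi$ on $\mathcal G(\X)$ such that $(\gamma_0,\gamma_1)\in\overline O$ almost surely and
$$(e_{1/2},e_{1/2+\tau})_*\pi\leq\frac{C}{\tau^n}\,\frac{\m^2}{\m^2(O)}\qquad\text{for all }\tau\in(0,\tfrac14].$$
\end{proposition}

\begin{proof}
By Proposition \ref{interior}, $\D(\frac12,\frac12+\tau)\geq\D(\frac12,\frac34)-C\geq\D(0,1)-C$. Apply (\ref{push}) and pass to the limit.
\end{proof}

The constant can be brought close to $1$ if volumes scale with exponent $n$ over a single step. This assumption at one ratio $1/k$ gives a conclusion at all smaller ratios.

\begin{proposition}[Sharp contraction]\label{sharp}
For each $\delta\in(0,\frac14)$ there are $\varepsilon>0$ and $k\in\N$, depending only on $\delta$ and $N$, with the following property. Let $O$ and $r$ be as above, with $|K|r^2\leq\varepsilon$. Let $O'\subseteq\Z\times\Z$ be a compact set which contains $(\gamma_a,\gamma_{a+1/k})$ for all $a\in[0,1-\frac1k]$ and all geodesics $\gamma$ in $\Z$ with $(\gamma_0,\gamma_1)\in O$. Assume that
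\begin{equation}\label{pinch}
k^n\,\m^2(O')\leq(1+\varepsilon)\,\m^2(O).
\end{equation}
Then there are $s\in[\frac14,\frac34-\frac1k]$ and a measure $\pi$ on $\mathcal G(\X)$ with total mass in $[1-\delta,1]$ such that
\begin{itemize}
\item[(i)] $\pi$-almost every $\gamma$ has length at most $r$ and satisfies $(\gamma_s,\gamma_{s+1/k})\in O'$;
\item[(ii)] $(e_s,e_{s+\tau})_*\pi\leq(1+\delta)\,\tau^{-n}\,\m^2/\m^2(O)$ for all $\tau\in(0,\frac1k]$;
\item[(iii)] $(e_s,e_1)_*\pi\ll\m^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a multiple $k$ of $4$ with $C/\sqrt k\leq\delta/4$, where $C$ is the constant of Proposition \ref{interior}(ii). Put $h(z):=e^z-1-z\geq0$, and choose $\varepsilon\in(0,1)$ with $6\varepsilon\leq\delta\,h(-\delta/4)$.

Since $O'$ is compact, $\limsup_i\m_i^2(O')\leq\m^2(O')$. Thus Lemma \ref{change} and (\ref{pinch}) give, for large $i$ and every $l$,
$$\int e^{Z_l}\,d\pi_i\leq\frac{k^n\,\m_i^2(O')}{\m_i^2(O)}\leq1+2\varepsilon.$$
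By (\ref{mean}), $\frac1k\sum_lZ_l\geq-\varepsilon$ pointwise. Therefore
$$\frac1k\sum_{l=0}^{k-1}\int h(Z_l)\,d\pi_i\leq3\varepsilon.$$
Half of the indices satisfy $\frac k4\leq l<\frac{3k}4$. For one of them, $\int h(Z_l)\,d\pi_i\leq6\varepsilon$. After passing to a subsequence, this index does not depend on $i$. Put $s:=l/k$ and $G_i:=\{Z_l\geq-\delta/4\}$. By Markov's inequality, $\pi_i(G_i)\geq1-\delta$.

On $G_i$, Proposition \ref{interior}(ii) gives
$$\D(s,s+\tau)-\D(0,1)\geq Z_l-\delta/4\geq-\delta/2\qquad\text{for all }\tau\in(0,\tfrac1k].$$
By Proposition \ref{interior}(i), also $\D(s,1)-\D(0,1)\geq-C$. Let $\pi$ be a subsequential limit of $\pi_i|_{G_i}$. Then (i) holds because $O'$ is closed, and (ii) and (iii) follow from (\ref{push}).
\end{proof}

\section{Densities}

For $x\in\X$ and $t>0$ put
$$\Theta(x,t):=\frac{\m(B_t(x))}{\omega_nt^n},\qquad\Theta_*(x):=\liminf_{t\to0}\Theta(x,t),\qquad\Theta^*(x):=\limsup_{t\to0}\Theta(x,t),$$
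where $\omega_n$ is the volume of the Euclidean unit ball. The following lemma also applies to each $\M_i$, viewed as the limit of a constant sequence.

\begin{lemma}\label{fraction}
For every $x_0\in\X$ and $\rho\leq r_0$ there is a Borel set $E\subseteq B_{3\rho}(x_0)$ with $\m(E)\geq c\,\m(B_{3\rho}(x_0))$ such that
$$\Theta(x,t)\geq c\,\Theta(x_0,\rho)\qquad\text{for all }x\in E\text{ and }t\leq\rho.$$
\end{lemma}

\begin{proof}
Let $B$ be the open ball in $\Z$ with center $x_0$ and radius $\rho$. Apply Proposition \ref{crude} with $O=B\times B$ and $r=2\rho$. The measure $(e_{1/2})_*\pi$ is concentrated on $\overline{B_{2\rho}(x_0)}$, and $\dd(\gamma_{1/2},\gamma_{1/2+\tau})\leq2\rho\tau$. Hence this measure has a density $f$ which satisfies, for $\m$-almost every $x$,
\begin{equation}\label{fbound}
f(x)\leq\frac{C\,\m(B_{3\rho\tau}(x))}{\tau^n\,\m(B)^2}\qquad\text{for all }\tau=2^{-j},\ j\geq2.
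\end{equation}
The choice $\tau=\frac14$ and the doubling property give $f\leq C/\m(B)$.

Let $E$ be the set of points of $B_{3\rho}(x_0)$ at which (\ref{fbound}) holds and $f\geq1/(2\m(B_{3\rho}(x_0)))$. Then $\int_Ef\,d\m\geq\frac12$, so that $\m(E)\geq c\,\m(B)\geq c\,\m(B_{3\rho}(x_0))$. For $x\in E$, (\ref{fbound}) reads $\m(B_{3\rho\tau}(x))\geq c\,\tau^n\m(B)$. This proves the claim for the radii $t=3\rho2^{-j}$. The remaining radii follow by monotonicity in $t$.
\end{proof}

\begin{proposition}[Dichotomy]\label{dich}
For $\m$-almost every $x\in\X$, either $0<\Theta_*(x)\leq\Theta^*(x)<\infty$ or $\Theta_*(x)=\infty$.
\end{proposition}

\begin{proof}
Let $\lambda\geq0$ be rational, and let $x_0$ be a density point of $\{\Theta_*\leq\lambda\}$. For all small $\rho$, this set meets the set $E$ of Lemma \ref{fraction}. Hence $c\,\Theta(x_0,\rho)\leq\lambda$ for all small $\rho$. For $\lambda=0$ this is impossible, so $\Theta_*>0$ almost everywhere. For $\lambda>0$ it shows that $\Theta^*<\infty$ almost everywhere on $\{\Theta_*\leq\lambda\}$.
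\end{proof}

We normalize the Hausdorff measure $\Ha^n$ so that it equals Lebesgue measure on Euclidean space. On $\M_i$ it is the Busemann measure. The weight $\theta_i:=d\m_i/d\Ha^n$ satisfies $\theta_i(x)=\lim_{t\to0}\m_i(B_t(x))/(\omega_nt^n)$.

\begin{definition}\label{defnc}
The sequence $(\M_i)$ is called non-collapsed if for every $R>0$,
$$\lim_{\lambda\to\infty}\liminf_{i\to\infty}\ \m_i\big(\{x\in B_R(o_i):\theta_i(x)>\lambda\}\big)=0.$$
\end{definition}

This holds whenever the weights are locally uniformly bounded from above. It holds in particular if $\m_i=\Ha^n/\Ha^n(B_1(o_i))$ and $\inf_i\Ha^n(B_1(o_i))>0$.

\begin{proposition}\label{finite}
If $(\M_i)$ is non-collapsed, then $\Theta_*<\infty$ $\m$-almost everywhere.
\end{proposition}

\begin{proof}
Suppose that $\{\Theta_*=\infty\}$ has measure $a>0$ in a ball $B_R(o)$ around the base point. Let $\lambda>0$. Vitali's theorem provides finitely many disjoint closed balls $\overline{B_{3\rho_j}(x_j)}$ with $x_j\in B_R(o)$, $\rho_j\leq r_0$ and $\Theta(x_j,\rho_j)>\lambda$, whose total measure is at least $a/2$. By doubling, $\sum_j\m(B_{\rho_j}(x_j))\geq ca$.

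Choose $x_j^i\in\M_i$ converging to $x_j$. For large $i$, the balls $B_{3\rho_j}(x^i_j)$ are disjoint and lie in $B_{R+1}(o_i)$. Moreover, $\m_i(B_{\rho_j}(x_j^i))\geq\frac12\m(B_{\rho_j}(x_j))$. Apply Lemma \ref{fraction} on $\M_i$ to each of these balls and let $t\to0$. We find that $\theta_i\geq c\lambda$ on a subset of $B_{R+1}(o_i)$ of measure at least $ca$. Since $\lambda$ is arbitrary, the sequence is not non-collapsed.
\end{proof}

\section{From Volume to Charts}

We use the following known results.
\begin{itemize}
\item[(A)] A $\CD(K,N)$ space supports a local Poincar\'e inequality \cite{ra}, so Cheeger's theorem \cite{ch} applies. Up to a null set, $\X$ is covered by countably many {\em charts}. A chart of dimension $p$ is a Borel set $U$ together with a Lipschitz map $\varphi:\X\to\R^p$ such that every Lipschitz function $f$ has, at almost every $x\in U$, a unique $Df(x)\in\R^p$ with
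$$f(y)-f(x)=Df(x)\cdot(\varphi(y)-\varphi(x))+o(\dd(x,y)).$$
We call $p$ the {\em analytic dimension} of $\X$ on $U$. Uniqueness means that $\xi\mapsto\Lip(\xi\cdot\varphi)(x)$ is a norm for almost every $x\in U$, where $\Lip(\cdot)(x)$ is the pointwise Lipschitz constant. A Borel subset of $U$ of positive measure, regarded as a metric measure space, has the same chart \cite{bsp}.
\item[(B)] For every chart, $\varphi_*(\m|_U)$ is absolutely continuous with respect to Lebesgue measure on $\R^p$ \cite{dmr}.
\item[(C)] If a metric measure space has a chart of dimension $n$ of full measure, and its lower and upper $n$-dimensional densities are positive and finite almost everywhere, then it is {\em $n$-rectifiable} \cite{bl}. This means that it is covered, up to a null set, by countably many Lipschitz images of subsets of $\R^n$, and that its measure is absolutely continuous with respect to $\Ha^n$.
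\item[(D)] At $\Ha^n$-almost every point of an $n$-rectifiable set of finite $\Ha^n$-measure, the density of $\Ha^n$ is $1$. Near such a point, a subset of density $1$ is mapped onto a subset of density $1$ of an $n$-dimensional normed space, with bi-Lipschitz constant tending to $1$ as the radius tends to $0$ \cite{ki}.
\end{itemize}

\begin{theorem}[Rectifiability]\label{main}
Let $(\X,\dd,\m)$ be a Finsler limit of type $(n,K,N)$.
\begin{itemize}
\item[(i)] The limit $\theta(x):=\lim_{t\to0}\Theta(x,t)$ exists in $(0,\infty]$ for $\m$-almost every $x$.
\item[(ii)] The set $\mathcal R$ on which this limit exists and lies in $(0,\infty)$ is $n$-rectifiable, and $\m|_{\mathcal R}=\theta\,\Ha^n|_{\mathcal R}$.
\item[(iii)] At $\m$-almost every point of $\mathcal R$, the measured tangent cone of $\X$ is unique. It is an $n$-dimensional normed space with a multiple of Lebesgue measure.
\item[(iv)] The analytic dimension equals $n$ almost everywhere on $\mathcal R$, and it is less than $n$ almost everywhere outside $\mathcal R$.
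\end{itemize}
\end{theorem}

\begin{proof}
Let $(U,\varphi)$ be a bounded chart of positive measure and of dimension $p$. Since $\Theta_*>0$ almost everywhere, $U$ has a subset of positive $\m$-measure and finite $\Ha^n$-measure. By (B), its image has positive Lebesgue measure in $\R^p$. Hence $p\leq n$.

If $p=n$, then (B) shows that for almost every $x\in U$,
$$\m(U\cap B_t(x))\leq\varphi_*(\m|_U)\big(\overline{B_{\Lip(\varphi)t}(\varphi(x))}\big)=O(t^n).$$
Thus $\Theta^*<\infty$ almost everywhere on $U$.

The main point is the converse. By Proposition \ref{dich} and (A), the set $\{\Theta_*<\infty\}$ is exhausted, up to a null set, by countably many compact sets $A$ of positive measure with the following properties. The set $A$ lies in a chart $(U,\varphi)$ of some dimension $p$, and there are $\Lambda,L,t_0>0$ such that for all $x\in A$,
\begin{align}
\Lambda^{-1}t^n\leq\m(B_t(x))&\leq\Lambda t^n&&\text{for all }t\leq t_0,\label{ahlfors}\\
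\Lip(\xi\cdot\varphi)(x)&\geq|\xi|/L&&\text{for all }\xi\in\R^p.\label{nondeg}
\end{align}
We fix such a set and show that $p\geq n$. Define
$$P_t:=\{(x,y)\in A\times\X:\dd(x,y)\leq t\},\qquad S_t:=\Big\{(x,y)\in P_t:|\varphi(x)-\varphi(y)|<\tfrac1{2L}\dd(x,y)\Big\}.$$

\begin{claim}\label{sep}
$\m^2(S_t)=o(t^n)$ as $t\to0$.
\end{claim}

Put
$$V(t):=t^{-n}\int_A\m(B_t(x))\,d\m(x),\qquad v:=\limsup_{t\to0}V(t).$$
By (\ref{ahlfors}), $0<v<\infty$. Passing from open to closed balls does not change the upper limit, so $\limsup_{t\to0}t^{-n}\m^2(P_t)=v$.

Fix $\delta\in(0,\frac14)$, and let $\varepsilon$ and $k$ be as in Proposition \ref{sharp}. For small $r$ consider the subsets of $\Z\times\Z$ given by
$$O:=\{\dd(x,A)<r,\ \dd(x,y)<r\},\qquad O':=\{\dd(x,A)\leq2r,\ \dd(x,y)\leq r/k\}.$$
They are related as required in that proposition, and $\m^2(O)\geq r^nV(r)$. If $\dd(x,A)\leq2r$, then $\overline{B_{r/k}(x)}$ lies in a ball of radius $4r$ centered in $A$. Since $A$ is compact, it follows that
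\begin{equation}\label{leak}
\m^2(O'\cap\{x\notin A\})\leq\Lambda(4r)^n\,\m(\{0<\dd(\cdot,A)\leq2r\})=o(r^n).
\end{equation}
Consequently $k^n\m^2(O')\leq r^n(v+o(1))$ as $r\to0$.

Now let $r\to0$ along a sequence on which $V(r)\to v$. We can fix $r$ such that $|K|r^2\leq\varepsilon$, $V(r)\geq(1-\delta)v$, inequality (\ref{pinch}) holds, and
$$k^n\m^2(O'\cap\{x\notin A\})\leq\tfrac\delta2\,\m^2(O).$$
Let $s$ and $\pi$ be given by Proposition \ref{sharp}. Its parts (i) and (ii), with $\tau=1/k$, show that $\pi(\gamma_s\notin A)\leq\delta$. So the restriction $\pi'$ of $\pi$ to $\{\gamma_s\in A\}$ has mass at least $1-2\delta$. For $t\leq r/k$, the measure
$$\nu_t:=(e_s,e_{s+t/r})_*\pi'$$
is concentrated on $P_t$ and satisfies
\begin{equation}\label{nu}
\nu_t\leq\frac{1+\delta}{t^n\,V(r)}\,\m^2.
\end{equation}

Next we show that $\nu_t(S_t)\to0$. Consider the pairs $(x,q)\in A\times\X$ for which
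\begin{equation}\label{diff}
\limsup_{y\to x}\frac{|\dd(y,q)-\dd(x,q)|-L\,|\varphi(y)-\varphi(x)|}{\dd(x,y)}\leq0.
\end{equation}
They form a Borel set. For fixed $q$, the function $\dd(\cdot,q)$ is $1$-Lipschitz. By (\ref{nondeg}), its differential has norm at most $L$ almost everywhere on $A$. So (\ref{diff}) holds for almost every $x\in A$, and by Fubini's theorem for $\m^2$-almost every pair in $A\times\X$. By Proposition \ref{sharp}(iii), it holds at $(\gamma_s,\gamma_1)$ for $\pi'$-almost every $\gamma$. On the other hand,
$$\dd(\gamma_s,\gamma_1)-\dd(\gamma_{s+\tau},\gamma_1)=\dd(\gamma_s,\gamma_{s+\tau}).$$
Therefore $(\gamma_s,\gamma_{s+t/r})\notin S_t$ for all sufficiently small $t$, for $\pi'$-almost every $\gamma$. Dominated convergence gives $\nu_t(S_t)\to0$.

We apply (\ref{nu}) to the set $P_t\setminus S_t$ and obtain
$$\frac{\m^2(S_t)}{t^n}\leq\frac{\m^2(P_t)}{t^n}-\frac{(1-2\delta-\nu_t(S_t))\,V(r)}{1+\delta}.$$
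Hence
$$\limsup_{t\to0}\frac{\m^2(S_t)}{t^n}\leq v\Big(1-\frac{(1-2\delta)(1-\delta)}{1+\delta}\Big)\leq4\delta v.$$
The sets $S_t$ do not depend on $\delta$, and Claim \ref{sep} follows.

\bigskip

In the rest of the proof, constants may depend on $A$ and $\varphi$. Put $\kappa:=1/(64L)$. Call a point $x\in A$ {\em $t$-bad} if there is $y\in\X$ with
$$t/4\leq\dd(x,y)\leq t/2\qquad\text{and}\qquad|\varphi(x)-\varphi(y)|\leq\kappa t.$$
The set $A_t$ of $t$-bad points is closed. Let $x$ and $y$ be as above, and put $\kappa':=\min\{1/8,\kappa/(1+\Lip(\varphi))\}$. Every $y'\in B_{\kappa't}(y)$ satisfies $t/8\leq\dd(x,y')\leq t$ and $|\varphi(x)-\varphi(y')|\leq2\kappa t$, so that $(x,y')\in S_t$. By doubling and (\ref{ahlfors}), this ball has measure at least $ct^n$. Claim \ref{sep} thus implies
\begin{equation}\label{bad}
\m(A_t)\leq Ct^{-n}\m^2(S_t)\to0\qquad\text{as }t\to0.
\end{equation}

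\begin{claim}
$p\geq n$.
\end{claim}

Fix $j\in\N$. By (\ref{bad}), for small $t$ the set
$$G:=A\setminus\bigcup_{i=0}^jA_{2^{-i}t}$$
has measure at least $\m(A)/2$. By (\ref{ahlfors}), $A$ is covered by at most $Ct^{-n}$ balls of radius $t/4$. For one of these balls $B$ we have $\m(G\cap B)\geq ct^n$. Here and below, the constants do not depend on $j$ and $t$.

Let $\Sigma$ be a maximal $2^{-j}t$-separated subset of $G\cap B$. The upper bound in (\ref{ahlfors}) gives $\#\Sigma\geq c\,2^{jn}$. The distance between two different points of $\Sigma$ lies in $[2^{-i}t/4,\,2^{-i}t/2]$ for some $i\in\{0,\dots,j\}$. Neither point is $2^{-i}t$-bad, so their images under $\varphi$ are more than $\kappa2^{-j}t$ apart. These images lie in a ball of radius $\Lip(\varphi)t$ in $\R^p$. Hence $\#\Sigma\leq C\,2^{jp}$. Since $j$ is arbitrary, $p\geq n$.

\bigskip

We have shown that $A$ has a chart of dimension $n$. By (\ref{ahlfors}) and the Lebesgue density theorem, (C) applies, and $A$ is $n$-rectifiable. By (\ref{ahlfors}), the measures $\m|_A$ and $\Ha^n|_A$ are comparable. Now (D) and the Lebesgue differentiation theorem show that $\theta$ exists almost everywhere on $A$ and equals the density of $\m|_A$ with respect to $\Ha^n|_A$.

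Together with Proposition \ref{dich}, this proves (i) and (iv). It also proves (ii), because an $\m$-null subset of $\{\Theta_*>0\}$ is $\Ha^n$-null. Finally, $\m$ is doubling. So a subset which has density $1$ at $x$ is $o(t)$-dense in $B_t(x)$. Therefore the blow-ups of $\X$ and of the subset in (D) have the same limit at almost every point of $A$. This proves (iii).
\end{proof}

\begin{corollary}[Non-collapsed limits]\label{noncoll}
If the sequence $(\M_i)$ is non-collapsed, then $(\X,\dd,\m)$ is $n$-rectifiable. At almost every point it has a unique tangent cone, which is an $n$-dimensional normed space.
\end{corollary}

\begin{proof}
Combine Proposition \ref{finite} with Theorem \ref{main}.
\end{proof}

\begin{remark}
The smooth approximation enters the proof of Theorem \ref{main} only through Propositions \ref{crude} and \ref{sharp}. The exponent in these statements is the dimension of the approximating manifolds. To treat the collapsed part, or an arbitrary $\CD(K,N)$ space, one would need them with the local dimension of $\X$ itself as the exponent. We do not know how to obtain this.
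\end{remark}

\section{Coverings and the First Betti Number}

Let $(\M,F,\m)$ be a closed Finsler manifold as in Section 2. Let $\hat\M\to\M$ be a connected normal covering, equipped with the lifted metric and the lifted measure $\hat\m$. For $x\in\M$, let $\hat x$ denote any lift of $x$, and put
$$\mathcal V(r):=r^{-n}\int_\M\hat\m(B_r(\hat x))\,d\m(x).$$

\begin{theorem}[Integrated Bishop-Gromov inequality]\label{bishop}
Assume that $\Ric_\infty\geq K$ with $K\leq0$. Then for all $r>0$ and $k\in\N$,
$$\mathcal V(kr)\leq e^{|K|(k^2-1)r^2/6}\,\mathcal V(r).$$
In particular, $\mathcal V(r)\leq e^{|K|r^2/6}\,\omega_n\int_\M\theta\,d\m$, where $\theta=d\m/d\Ha^n$.
\end{theorem}

\begin{proof}
The measure $\hat\m^2$ descends to a measure $\mu$ on the quotient of $\hat\M\times\hat\M$ by the diagonal action of the deck group, and $\mu(\{\dd<r\})=r^n\mathcal V(r)$. The maps $T_{s,t}$ are equivariant, so Lemma \ref{change} holds on this quotient. For each $l=0,\dots,k-1$ it gives
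$$\int_{\{\dd<kr\}}e^{Z_l}\,d\mu\leq k^n\mu(\{\dd<r\}).$$
By (\ref{mean}) and Jensen's inequality, $\frac1k\sum_le^{Z_l}\geq e^{K(k^2-1)r^2/6}$ on $\{\dd<kr\}$. Averaging over $l$ proves the first claim. For the second, replace $r$ by $r/k$ and let $k\to\infty$.
\end{proof}

\begin{corollary}[First Betti number]\label{betti}
For every $N<\infty$ there is $\varepsilon>0$ such that each closed reversible Finsler manifold of dimension $n\leq N$ with $\mathsf{diam}(\M)=1$ and $\Ric_N\geq-\varepsilon$ satisfies $b_1(\M)\leq n$.
\end{corollary}

\begin{proof}
The case $n=1$ is trivial. Let $n\geq2$, and suppose that $b:=b_1(\M)\geq n+1$. Let $\hat\M$ be the covering with deck group $H_1(\M;\mathbb Z)/\text{torsion}$, and fix $\hat x_0\in\hat\M$. We use a lemma of Gromov \cite[Chapter 5]{gr}, whose proof involves only the length metric. It provides a subgroup isomorphic to $\mathbb Z^b$ with a basis whose elements move $\hat x_0$ by at most $2$, while every non-trivial element moves $\hat x_0$ by at least $1$.

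For $q\in\N$ put $R:=2(n+1)q+2$. Consider the combinations of $n+1$ basis elements with coefficients in $\{1,\dots,q\}$. They yield $q^{n+1}$ disjoint translates of $B_{1/2}(\hat x_0)$ inside $B_{R-1}(\hat x_0)$. Every $x\in\M$ has a lift $\hat x$ within distance $1$ of $\hat x_0$. For $\varepsilon\leq1$, the doubling property therefore gives
$$\hat\m(B_R(\hat x))\geq q^{n+1}\,\hat\m(B_{1/2}(\hat x_0))\geq c\,q^{n+1}\,\hat\m(B_1(\hat x)).$$
We integrate over $\M$ and apply Theorem \ref{bishop} with $r=1$ and $k=R$. This yields
$$c\,q^{n+1}\leq R^n\,e^{\varepsilon R^2/6}.$$
The inequality fails if first $q$ is chosen large and then $\varepsilon$ small, both depending only on $N$.
\end{proof}

\end{document}
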